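\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{A converse to the clustering theorem for translation invariant states in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that a translation invariant pure state of a quantum spin system on $\Z^2$ is a gapped ground state whenever its mutual information decays faster than every power of the distance. More precisely, it is the unique zero energy state of a translation invariant, frustration free interaction with rapidly decaying tails, and the Hamiltonian has a spectral gap. The interaction can be taken to have exponential tails if the mutual information decays exponentially, and finite range if it vanishes beyond some distance. No Markov property or tensor network description is assumed. The statement is false without translation invariance.
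\end{abstract}

\section{Introduction}
A spectral gap above the ground state of a quantum spin system forces correlations to decay~\cite{HK,NS}. It is natural to ask for a converse: is a pure state with short range correlations the gapped ground state of \emph{some} local Hamiltonian? We consider this question on the square lattice, and measure correlations by the mutual information $I(X:Y)$. Suppose that for each rectangle $X$ and each set $Y$ at distance more than $r$ from it, $I(X:Y)$ is bounded by a power of $|X|$ times a rapidly decreasing function of $r$. We show that if the state is translation invariant, the answer is yes (Theorem~\ref{thm:gap}).

The question matters because gapped phases are commonly studied through a single state, with the Hamiltonian left implicit. Our result gives a sufficient condition for being a gapped ground state that involves only the correlations between distant regions. It also shows that such a state is singled out among all states by the translates of one almost local observable. This is not evident from the hypothesis: there are pure states without translation symmetry that have no correlations at all beyond a fixed distance, and yet hide a qubit at arbitrarily large scales. Note that decay of mutual information is a stronger requirement than decay of two-point functions. We make no claim under the weaker hypothesis, or in higher dimensions.

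Earlier converse results assume more structure. In one dimension, pure finitely correlated states have gapped parent Hamiltonians~\cite{FNW}. For tensor network states in two dimensions, Kastoryano, Lucia and P\'erez-Garc\'ia obtain a gap from a factorization property of the boundary states~\cite{KLP}. Gapped parent Hamiltonians have also been found for particular states, such as the strongly deformed toric code~\cite{MWA}. The closest result we know is due to Kim, Lin, Ranard and Shi~\cite{KLRS}, who start from the two axioms of the entanglement bootstrap~\cite{SKK}. The first axiom expresses the vanishing of a mutual information and the second is a Markov property. If both hold exactly, they construct a commuting parent Hamiltonian, and they do not need translation invariance. As they point out, however, most natural states satisfy the axioms only approximately. We assume an approximate form of the first axiom, for rectangles of all sizes, and no form of the second. Our Hamiltonian need not be commuting.

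The usual tool in gap problems is the family of support projections of the reduced density matrices, as in the martingale method~\cite{N96}. In our situation these matrices may have full rank, so that their supports carry no information. We therefore pass to a scaling limit and consider the subspace of vectors whose excitations lie outside a given rectangle. Subspaces of localized excitations, together with the fact that their projections belong to the algebra of the complementary region, were used by Naaijkens to prove Haag duality for the toric code~\cite{Naa}. We show that the angle between the subspaces of two overlapping rectangles is bounded below, however thin the overlap is. Here we use Kim's observation that weak monotonicity bounds a conditional mutual information by local data~\cite{Kim}, and a recovery inequality from~\cite{SBT}. The uniformity of the bound forces the two projections to commute. Back on the lattice this yields an inequality between different length scales, from which the gap follows by a variant of Knabe's argument~\cite{Kna}.

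Section~\ref{sec:setting} fixes the notation and introduces local operators that test for the state. In Section~\ref{sec:gluing} we show that large tests are controlled by small ones. The Hamiltonian is constructed in Section~\ref{sec:gap}, which ends with the counterexample mentioned above.

\section{The setting}\label{sec:setting}
Each site of $\Z^2$ carries the Hilbert space $\mathbb{C}^d$. We write $\A$ for the quasi-local algebra, $\A(X)$ for the observables localized in $X$, and $\tau_x$ for the translations. Distances are taken in the maximum norm $|\cdot|$, and $X^{+r}$ is the set of sites at distance at most $r$ from $X$. All rectangles have sides parallel to the axes. We put
\[
\Lambda_n=[-2^n,2^n]^2\cap\Z^2 .
\]
A sequence is called \emph{negligible} if it is $O(2^{-pn})$ for every $p$. An observable $a$ is \emph{almost local} if $\dist(a,\A(\Lambda_n))$ is negligible. It has \emph{exponential tails} if this distance is $O(\exp(-c2^n))$ for some $c>0$.

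Let $\omega$ be a pure state with GNS representation $(\mc H,\Omega)$. Since $\A$ is simple, we regard it as acting faithfully on $\mc H$. Put $\mc D=\{a\Omega: a\text{ almost local}\}$. If $\Phi=\Phi^*$ is almost local, the interaction $\sum_x\tau_x(\Phi)$ generates a dynamics which preserves the almost local observables, by the Lieb--Robinson bound~\cite{NSY,KS}. Suppose that moreover $\Phi\ge0$ and $\omega(\tau_x(\Phi))=0$ for all $x$. Then $\tau_x(\Phi)\Omega=0$, and the dynamics is implemented by a positive self-adjoint operator $H$ with
\[
H\varphi=\sum_{x\in\Z^2}\tau_x(\Phi)\varphi\qquad(\varphi\in\mc D).
\]
The sum converges absolutely. The domain $\mc D$ is dense and invariant under $e^{itH}$, so it is a core for $H$.

For finite $X$, the density matrix of a state $\sigma$ on $X$ is written $\sigma_X$. Entropies $S(X)$ refer to $\omega$ unless another state is indicated, and logarithms are natural. We write $AB$ for a disjoint union, and put $S(C|B)=S(BC)-S(B)$, $I(B:C)=S(C)-S(C|B)$ and $I(A:C|B)=S(C|B)-S(C|AB)$. Adding a site changes an entropy by at most $\log d$. We use strong subadditivity, also in the form of \emph{weak monotonicity}:
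\begin{equation}\label{eq:wm}
S(C|B)_\sigma+S(C|D)_\sigma\ge0\qquad\text{for disjoint }B,C,D .
\end{equation}
See~\cite{OP} for these and other standard properties of entropy.

We also need the following result of Sutter, Berta and Tomamichel~\cite[Section~4]{SBT}. For each density matrix $\sigma_{ABC}$ there is a channel $\mc R$ from $B$ to $BC$, \emph{depending only on $\sigma_{BC}$}, such that $I(A:C|B)_\sigma$ is at least the measured relative entropy of $\sigma_{ABC}$ with respect to $(\mathrm{id}_A\otimes\mc R)(\sigma_{AB})$. In particular, let $0\le h\le1$ have expectations $p$ and $q$ in these two states. Then
\begin{equation}\label{eq:sbt}
I(A:C|B)_\sigma\ \ge\ p\log\frac pq+(1-p)\log\frac{1-p}{1-q}.
\end{equation}
The right hand side is at least $2(p-q)^2$, and at least $p\log(1/q)-\log2$.

\begin{definition}\label{def:decay}
Let $\mu(X,r)$ be the supremum of $I(X:Y)$ over all finite $Y$ disjoint from $X^{+r}$. We say that $\omega$ has \emph{rapidly decaying mutual information} if there are a constant $\kappa$ and a function $F$, with $F(r)=O(r^{-p})$ for every $p$, such that
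\[
\mu(X,r)\le|X|^\kappa F(r)\qquad\text{for all rectangles $X$ and all $r\ge1$.}
\]
\end{definition}

Until the example at the end of the paper, $\omega$ is a translation invariant pure state with this property.

Write $\mc H=\mc H_{X^{+r}}\otimes\mc H_E$, where the first factor is the Hilbert space of the spins in $X^{+r}$. By purity, the observables outside $X^{+r}$ generate all bounded operators on $\mc H_E$. The martingale convergence of relative entropy~\cite{OP} then gives
\begin{equation}\label{eq:mu}
\mu(X,r)=I(X:E)=S(X)+S(X^{+r})-S(X^{+r}\setminus X).
\end{equation}
When this is small, $X$ is almost purified by the surrounding collar, and this can be tested locally. The next lemma is an instance of the standard decoupling argument; compare~\cite{FHKK}.

\begin{lemma}\label{lem:test}
For each rectangle $X$ and each $r\ge1$ there is $k\in\A(X^{+r})$, with $0\le k\le1$, such that
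\begin{enumerate}[(a)]
\item $\omega(1-k)\le\mu(X,r)$;
\item $\norm{ak}\le\norm{a\Omega}$ for all $a\in\A(X)$;
\item $\norm{\sigma_{XY}-\omega_X\otimes\sigma_Y}_1\le4\,\sigma(1-k)^{1/2}$ for every state $\sigma$ and every finite, possibly empty, set $Y$ disjoint from $X^{+r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mu=\mu(X,r)$ and $B=X^{+r}\setminus X$. The density matrix $\omega_E$ has finite rank. By~\eqref{eq:mu}, the squared fidelity of $\omega_{XE}$ and $\omega_X\otimes\omega_E$ is at least $e^{-\mu}\ge1-\mu$. Let $\chi\in\mc H_X\otimes\mc H_X'$ purify $\omega_X$. Uhlmann's theorem gives a finite-dimensional space $\mc F$, an isometry $W:\mc H_B\to\mc H_X'\otimes\mc F$ and a unit vector $\xi\in\mc F\otimes\mc H_E$ with $|\langle\chi\otimes\xi,W\Omega\rangle|^2\ge1-\mu$. Set
\[
k=W^*\bigl(|\chi\rangle\langle\chi|\otimes1_{\mc F}\bigr)W .
\]
Then (a) holds. Since $W$ does not act on $X$, we have $\norm{ak}\le\norm{a\chi}=\norm{a\Omega}$, which is (b).

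For (c), let $\varphi$ purify the restriction of $\sigma$ to $X^{+r}\cup Y$. The vector $W\varphi$ has squared overlap $\sigma(k)$ with a unit vector of the form $\chi\otimes\xi'$. Hence $\sigma_{XY}$ is within $2\sigma(1-k)^{1/2}$ in trace norm of a product $\omega_X\otimes\nu_Y$. The same bound then holds for $\norm{\sigma_Y-\nu_Y}_1$, and (c) follows.
\end{proof}

For each $n\ge0$ we fix such an operator $k_n\in\A(\Lambda_{n+1})$ for $X=\Lambda_n$ and $r=2^n$. We put $h_n=1-k_n$.

\section{Gluing}\label{sec:gluing}
The aim of this section is to show that a state which passes the tests on a family of overlapping squares also passes the test on a larger square.

\begin{theorem}\label{thm:gluing}
Let $m\ge1$ and $\varepsilon>0$. For all sufficiently large $n$,
\begin{equation}\label{eq:gluing}
h_{n+m}^2\ \le\sum_{x\in\Z^2,\ |x|\le2^{m+1}}\tau_{2^nx}(h_n^2)+\varepsilon .
\end{equation}
\end{theorem}

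We begin with the entropy $s(a,b)$ of a rectangle of width $a$ and height $b$. It has the form that is expected in a topologically ordered state~\cite{KP,LW}. What we need is that the constant term converges.

\begin{lemma}\label{lem:entropy}
There are $\alpha,\beta,\gamma\ge0$ such that
\[
s(a,b)=\alpha a+\beta b-\gamma+o(1)
\]
as $a,b\to\infty$ with $a/b$ and $b/a$ bounded.
\end{lemma}
\begin{proof}
By strong subadditivity and translation invariance, $s$ is concave in each variable, with $s(0,b)=s(a,0)=0$. Thus $s(a+1,b)-s(a,b)$ decreases to $\alpha(b):=\lim_as(a,b)/a\le b\log d$. The function $\alpha(b)$ is concave and non-negative, hence non-decreasing. Define $\beta(a)$ likewise.

We first show that $\alpha(b)$ converges quickly. Let $X$ be an $a\times b$ rectangle with $a=b^4$, so that $\mu(X,b)$ is bounded as $b\to\infty$. Place $N$ copies of $X$ in a row, with gaps of width $b$. Their union has entropy at least $N(s(a,b)-\mu(X,b))$. Filling the gaps and letting $N\to\infty$ gives
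\[
(a+b)\alpha(b)\ge s(a,b)-\mu(X,b)-b^2\log d .
\]
Hence $s(a,b)\le a\alpha(b)+O(b^2)$. The frame $X^{+b}\setminus X$ consists of two translates of $X$ and $6b^2$ further sites. By~\eqref{eq:mu} and subadditivity,
\[
a\,\alpha(3b)\le S(X^{+b})=S(X^{+b}\setminus X)-S(X)+\mu(X,b)\le s(a,b)+O(b^2).
\]
It follows that $\alpha(3b)-\alpha(b)=O(b^{-2})$. So $\alpha(b)$ increases to a finite limit $\alpha$, and $\alpha-\alpha(b)=O(b^{-2})$. The same holds for $\beta(a)$.

Put $f(a,b)=s(a,b)-\alpha a-\beta b$. For some constant $c$ we now have
\begin{equation}\label{eq:mono}
f(a+1,b)\ge f(a,b)-c\,b^{-2},\qquad f(a,b+1)\ge f(a,b)-c\,a^{-2}.
\end{equation}
Thus $f(\ell',\ell')\ge f(\ell,\ell)-2c/\ell$ for $\ell\le\ell'\le2\ell$. Summing over dyadic scales gives $f(\ell',\ell')\ge f(\ell,\ell)-4c/\ell$ for all $\ell'\ge\ell$. Therefore $f(\ell,\ell)$ has a limit in $(-\infty,+\infty]$.

To bound the limit, consider an array of $\ell\times\ell$ squares labelled by $(i,j)$ with $0\le i,j\le2N$. Let $B$, $C$ and $D$ be the unions of the squares whose labels are (even, odd), (odd, odd) and (odd, even), respectively. Then $BC$ consists of $N$ horizontal bars and $CD$ of $N$ vertical bars. Each of $B$ and $D$ consists of $N(N+1)$ squares at mutual distances greater than $\ell$. Let $\mu_\ell=\mu(X,\ell)$ for an $\ell\times\ell$ square $X$. By~\eqref{eq:wm},
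\[
\begin{split}
2N(N+1)\bigl(s(\ell,\ell)-\mu_\ell\bigr)&\le S(B)+S(D)\le S(BC)+S(CD)\\
&\le N\,s\bigl((2N+1)\ell,\ell\bigr)+N\,s\bigl(\ell,(2N+1)\ell\bigr).
\end{split}
\]
Dividing by $2N^2$ and letting $N\to\infty$, we find $s(\ell,\ell)-\mu_\ell\le\ell\alpha(\ell)+\ell\beta(\ell)$. Hence $f(\ell,\ell)\le\mu_\ell\to0$, and the limit is a number $-\gamma\le0$. Finally,~\eqref{eq:mono} compares a rectangle of bounded aspect ratio with its inscribed and circumscribed squares, up to $o(1)$.
\end{proof}

Next we set up the scaling limit. Fix a free ultrafilter $\mc U$ on $\mathbb{N}$. Until the proof of Theorem~\ref{thm:gluing} is complete, limits in $n$ are taken along $\mc U$. Let $\mc K$ be the ultrapower of $\mc H$. This is the Hilbert space of bounded sequences $\varphi=(\varphi_n)$, modulo null sequences, with inner product $\lim\langle\varphi_n,\psi_n\rangle$. Bounded sequences in $\A$ act on $\mc K$.

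For bounded $G\subset\mathbb{R}^2$ put $G_n=2^nG\cap\Z^2$. Let $G$ be a compact rectangle with non-empty interior $G^\circ$, and let $\epsilon>0$. Any sequence of operators as in Lemma~\ref{lem:test}, for $X=G_n$ and $r=\lfloor\epsilon2^n\rfloor$, defines an operator on $\mc K$. We call it a \emph{test for $G$}. Its \emph{support} is the closed $\epsilon$-neighbourhood of $G$, again a rectangle. The expectations in $\omega$ of the terms of a test tend to one.

\begin{definition}
For a bounded open rectangle $Q\subset\mathbb{R}^2$, let $\mc K_Q$ be the space of vectors that are fixed by all tests supported in $Q$. The projection onto $\mc K_Q$ is denoted by $P_Q$.
\end{definition}

Clearly $P_Q$ decreases as $Q$ grows, and $P_{G^\circ}$ decreases to $P_Q$ as the compact rectangle $G$ increases to $Q$.

\begin{lemma}\label{lem:proj}
\begin{enumerate}[(a)]
\item A unit vector $\varphi$ lies in $\mc K_Q$ if and only if, for each compact rectangle $G\subset Q$, the trace distance between $\omega_{G_n}$ and the marginal of $\varphi_n$ on $G_n$ tends to zero.
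\item If $Q\cap Q'=\emptyset$, then $P_Q$ and $P_{Q'}$ commute.
\item If $k$ is a test for $G$, then $k=P_{G^\circ}kP_{G^\circ}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\varphi$ is fixed by a test for $G$, the marginals converge by Lemma~\ref{lem:test}(c). If the marginals converge on the support of a test $k$, then $\langle\varphi,k\varphi\rangle=1$, so $k\varphi=\varphi$. This proves (a). The projection $P_Q$ lies in the von Neumann algebra generated by the tests supported in $Q$, so (b) follows from locality. For (c), let $k'$ be a test supported in $G^\circ$. Lemma~\ref{lem:test}(a) and (b) give $(1-k')k=0$. Hence the range of the self-adjoint operator $k$ lies in $\mc K_{G^\circ}$.
\end{proof}

In the next two statements $J$ is a bounded open interval, $u_0<u_1<u_2<u_3$, and
\[
Q=(u_0,u_2)\times J,\qquad Q'=(u_1,u_3)\times J .
\]
The point of the following lemma is that the constant does not depend on the width of the overlap.

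\begin{lemma}\label{lem:angle}
Put $\lambda=1-e^{-4\gamma}/8$. If $\varphi\in\mc K_{Q'}$ is orthogonal to $\mc K_{Q\cup Q'}$, then $\norm{P_Q\varphi}\le\lambda\norm{\varphi}$.
\end{lemma}
\begin{proof}
Assume $\norm{\varphi}=1$. It suffices to show that $\norm{\varphi-\psi}\ge e^{-2\gamma}/2$ for all unit vectors $\psi\in\mc K_Q$, because $\psi=P_Q\varphi/\norm{P_Q\varphi}$ gives $\norm{\varphi-\psi}^2=2-2\norm{P_Q\varphi}$. So suppose that $\norm{\varphi-\psi}<\theta<1$.

Fix a compact rectangle $G\subset Q\cup Q'$. Choose numbers
\[
u_0<x_0<u_1<x_1<x_2<u_2<x_3<x_4<u_3
\]
and a half-open interval $J'$ with closure in $J$, such that $G$ lies in the interior of $[x_0,x_4)\times J'$. The four rectangles $[x_i,x_{i+1})\times J'$ are called $A,B,C,B'$, from left to right. Let $D$ consist of two half-open rectangles of the same width as $C$, attached directly above and below $C$. We take them so thin that $BCB'D$ lies in a compact rectangle $G'\subset Q'$. Note that the closure of $AB$ lies in $Q$. We use the same letters for the lattice regions $A_n,B_n,\dots$.

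By Lemma~\ref{lem:proj}(a) and Uhlmann's theorem, we can represent $\varphi$ by unit vectors $\varphi_n$ whose marginal on $G'_n$ is \emph{exactly} $\omega_{G'_n}$. Let $\sigma$ be the vector state of $\varphi_n$. By~\eqref{eq:wm},
\[
I(A:C|BB')_\sigma\le S(C|BB')_\sigma+S(C|D)_\sigma=S(C|BB')+S(C|D).
\]
In the state $\omega$, the mutual information between $B'$ and $AB$ tends to zero, as does that between the two parts of $D$. If $C$ is an $a\times b$ rectangle, Lemma~\ref{lem:entropy} therefore gives
\[
S(C|BB')=\alpha a-\beta b+\gamma+o(1),\qquad S(C|D)=\beta b-\alpha a+\gamma+o(1).
\]
The first formula also holds for $S(C|ABB')$. Consequently
\begin{equation}\label{eq:cmi}
\lim I(A:C|BB')_\sigma\le2\gamma,\qquad\lim I(A:C|BB')_\omega=0 .
\end{equation}

There is a test for the closure of $B'$ whose support lies in $Q'$ and is disjoint from $AB$. It fixes $\varphi$, so $\norm{\sigma_{ABB'}-\sigma_{AB}\otimes\omega_{B'}}_1\to0$ by Lemma~\ref{lem:test}(c). The same holds with $\omega$ in place of $\sigma$. Since $\psi\in\mc K_Q$, Lemma~\ref{lem:proj}(a) now yields
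\begin{equation}\label{eq:close}
\lim\tfrac12\norm{\sigma_{ABB'}-\omega_{ABB'}}_1=\lim\tfrac12\norm{\sigma_{AB}-\omega_{AB}}_1\le\norm{\varphi-\psi}<\theta .
\end{equation}

Let $k$ be a test for $G$ supported in $ABCB'$, and let $h$ be the $n$-th term of $1-k$. We apply~\eqref{eq:sbt} with $BB'$ as the conditioning system. As $\sigma$ and $\omega$ agree on $BCB'$, the same channel $\mc R$ serves for both. Since $\omega(h)\to0$, the second part of~\eqref{eq:cmi} shows that the expectation of $h$ in $(\mathrm{id}\otimes\mc R)(\omega_{ABB'})$ tends to zero. By~\eqref{eq:close}, its expectation in $(\mathrm{id}\otimes\mc R)(\sigma_{ABB'})$ has a limit smaller than $\theta$. The first part of~\eqref{eq:cmi} then gives
\[
2\gamma+\log2\ \ge\ \langle\varphi,(1-k)\varphi\rangle\log\frac1\theta\ \ge\ \norm{(1-P_{G^\circ})\varphi}^2\log\frac1\theta ,
\]
where the last step is Lemma~\ref{lem:proj}(c). As $G$ increases to $Q\cup Q'$, we have $P_{G^\circ}\varphi\to P_{Q\cup Q'}\varphi=0$. Hence $\theta\ge e^{-2\gamma}/2$, as required.
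\end{proof}

\begin{corollary}\label{cor:commute}
We have $P_QP_{Q'}=P_{Q\cup Q'}$, and hence
\begin{equation}\label{eq:union}
1-P_{Q\cup Q'}\le(1-P_Q)+(1-P_{Q'}).
\end{equation}
\end{corollary}
\begin{proof}
Let $\varphi\in\mc K_{Q'}$ be orthogonal to $\mc K_{Q\cup Q'}$. For $u_1<u\le u_2$ put $\varphi^u=P_{(u_0,u)\times J}\,\varphi$. This vector is still orthogonal to $\mc K_{Q\cup Q'}$. By Lemma~\ref{lem:proj}(b) it lies in $\mc K_{(u,u_3)\times J}$. For $u<u'\le u_2$, Lemma~\ref{lem:angle} thus gives
\[
\norm{\varphi^{u'}}=\norm{P_{(u_0,u')\times J}\,\varphi^u}\le\lambda\norm{\varphi^u}.
\]
We can insert arbitrarily many points between $u_1$ and $u_2$, so $P_Q\varphi=\varphi^{u_2}=0$. This proves the first claim. In particular the two projections commute, which implies~\eqref{eq:union}.
\end{proof}

The corollary also holds with the two coordinates interchanged.

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
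Suppose that~\eqref{eq:gluing} fails for infinitely many $n$, and choose $\mc U$ to contain the set of these $n$. For each of them take a unit vector $\varphi_n$ in which the inequality is violated. This defines a unit vector $\varphi\in\mc K$.

Let $Q$ be the union of the squares $Q_x=x+(-1,1)^2$ with $x\in\Z^2$ and $|x|\le2^{m+1}$. Applying~\eqref{eq:union} along each row and then to the rows, we obtain $1-P_Q\le\sum_x(1-P_{Q_x})$. The sequence $(k_{n+m})_n$ is a test supported in $Q$, so $(h_{n+m}^2)_n\le1-P_Q$. The sequence $(\tau_{2^nx}(k_n))_n$ is a test for the closure of $Q_x$, so $1-P_{Q_x}\le(\tau_{2^nx}(h_n^2))_n$ by Lemma~\ref{lem:proj}(c). Thus~\eqref{eq:gluing} holds on $\mc K$ with $\varepsilon=0$, contrary to the choice of $\varphi$.
\end{proof}

\section{The spectral gap}\label{sec:gap}
We can now state the main result.

\begin{theorem}\label{thm:gap}
Let $\omega$ be a translation invariant pure state on $\Z^2$ with rapidly decaying mutual information. Then there is an almost local $\Phi\ge0$ with the following properties.
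\begin{enumerate}[(i)]
\item A state $\sigma$ satisfies $\sigma(\tau_x(\Phi))=0$ for all $x$ if and only if $\sigma=\omega$.
\item In the GNS representation of $\omega$, the Hamiltonian $\sum_x\tau_x(\Phi)$ has kernel $\mathbb{C}\Omega$ and spectrum contained in $\{0\}\cup[1,\infty)$.
\item If the function $F$ in Definition~\ref{def:decay} decays exponentially, then $\Phi$ has exponential tails. If $F(r)=0$ for large $r$, then $\Phi$ has finite support.
\end{enumerate}
\end{theorem}

There are two errors to remove: the operators $h_n$ annihilate $\Omega$ only approximately, and the constant $\varepsilon$ in~\eqref{eq:gluing} cannot be summed over the lattice. We deal with both by multiplying the $h_n$ over all larger scales.

Put $\eta_n=\mu(\Lambda_n,2^n)^{1/2}$ and $\delta_n=\sum_{j\ge n}\eta_j$. These sequences are negligible. Lemma~\ref{lem:test} gives
\[
\norm{h_n-h_nh_{n+1}}=\norm{h_nk_{n+1}}\le\norm{h_n\Omega}\le\eta_n .
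\]
Hence the limit
\[
t_n=\lim_{j\to\infty}h_nh_{n+1}\cdots h_j
\]
exists in norm. It satisfies $\norm{t_n}\le1$, $t_n\Omega=0$ and $t_n=h_nt_{n+1}$. For $j\ge n$,
\begin{equation}\label{eq:tail}
\norm{t_n-h_n\cdots h_j}\le\delta_j,\qquad h_n\cdots h_j\in\A(\Lambda_{j+1}).
\end{equation}
The observable $\Phi$ will be a multiple of $t_n^*t_n$ for one large $n$.

For a vector $\varphi$ in any representation of $\A$, and $N\ge2$, put
\[
R_N(\varphi)=\sum_{j\ge N}\delta_{j-2}\norm{t_{j+1}\varphi}.
\]

\begin{lemma}\label{lem:absorb}
Let $n\le N-2$ and $|x|\le2^{N-1}$. If $b=\tau_x(t_n)$ or $b=[t_n,\tau_x(t_n)]$, then
\[
\norm{b\varphi-bt_N\varphi}\le8R_N(\varphi).
\]
\end{lemma}
\begin{proof}
For $j\ge N$,~\eqref{eq:tail} provides $b_j\in\A(\Lambda_j)$ with $\norm{b-b_j}\le4\delta_{j-2}$. Since $b\Omega=0$, Lemma~\ref{lem:test}(b) gives
\[
\norm{bk_j}\le\norm{b_j\Omega}+4\delta_{j-2}\le8\delta_{j-2}.
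\]
In particular $\norm{b-bt_j}\le\norm{bk_j}+\norm{b}\delta_j\to0$. As $t_{j+1}-t_j=k_jt_{j+1}$, we obtain $b-bt_N=\sum_{j\ge N}bk_jt_{j+1}$, and the estimate follows.
\end{proof}

Because the lemma holds in every representation, it remains true if all operators, including those in $R_N$, are translated by the same $y\in\Z^2$. The same applies to the inequalities we derive from it.

For $\varphi\in\mc D$ define
\[
e_n=e_n(\varphi)=2^{-n}\Bigl(\sum_{y\in\Z^2}\norm{\tau_y(t_n)\varphi}^2\Bigr)^{1/2}.
\]
For fixed $\varphi=a\Omega$ this sequence is bounded. Indeed, $\tau_y(t_n)\varphi=[\tau_y(t_n),a]\Omega$. By~\eqref{eq:tail}, for $|y|>2^{n+2}$ the commutator decays faster than any power of $|y|$, uniformly in $n$. There are only $O(4^n)$ other terms.

\begin{lemma}\label{lem:scales}
There is $n_0$ such that for all $n\ge n_0$ the following hold.
\begin{enumerate}[(a)]
\item $e_j\le20^{j-n}e_n$ for all $j\ge n$ and all $\varphi\in\mc D$.
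\item If a state $\sigma$ satisfies $\sigma(\tau_y(t_n^*t_n))=0$ for all $y$, then $\sigma=\omega$.
\end{enumerate}
Moreover, for each $m\ge1$ and all sufficiently large $n$, we have $e_{n+m}\le6e_n$ for all $\varphi\in\mc D$.
\end{lemma}
\begin{proof}
Fix $m$ and put $N=n+m+2$. Sums over $x$ run over the $(2^{m+2}+1)^2$ points with $|x|\le2^{m+1}$. By Theorem~\ref{thm:gluing} and $\norm{t_n-h_n}\le\delta_n$, there are $\varepsilon_n\to0$ such that
\[
\norm{t_{n+m}\xi}\le\Bigl(\sum_x\norm{\tau_{2^nx}(t_n)\xi}^2\Bigr)^{1/2}+\varepsilon_n\norm{\xi}
\]
for every vector $\xi$ in every representation. Take $\xi=t_N\varphi$ and apply Lemma~\ref{lem:absorb} on both sides. With a constant $c_m$ depending only on $m$, this gives
\begin{equation}\label{eq:relative}
\norm{t_{n+m}\varphi}\le\Bigl(\sum_x\norm{\tau_{2^nx}(t_n)\varphi}^2\Bigr)^{1/2}+\varepsilon_n\norm{t_N\varphi}+c_mR_N(\varphi).
\end{equation}

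Let $\varphi\in\mc D$ and put $M_n=\sup_{j\ge n}20^{n-j}e_j$, which is finite. Translate~\eqref{eq:relative} by $y$, take the $\ell^2$-norm in $y$, and divide by $2^{n+m}$. Since $2^{m+2}+1\le5\cdot2^m$, we get
\begin{equation}\label{eq:recursion}
e_{n+m}\le5e_n+\varepsilon_n'M_n,\qquad
\varepsilon_n'=4\cdot20^{m+2}\varepsilon_n+c_m\sum_{j\ge N}40^{j+1-n}\delta_{j-2}.
\end{equation}
The numbers $\varepsilon_n'$ do not depend on $\varphi$ and tend to zero.

First let $m=1$, and choose $n_0$ such that $\varepsilon_n'\le1$ for $n\ge n_0$. For $j\ge n\ge n_0$ we then have
\begin{equation}\label{eq:step}
e_{j+1}\le10M_j\le10\cdot20^{j-n}M_n .
\end{equation}
Thus $M_n\le\max(e_n,M_n/2)$, so $M_n=e_n$. This is (a). Substituting it in~\eqref{eq:recursion} for general $m$ gives the last assertion.

For (b), let $\varphi$ be the GNS vector of $\sigma$, and replace $e_j$ by $\sup_y\norm{\tau_y(t_j)\varphi}\le1$. Taking suprema in~\eqref{eq:relative} with $m=1$ gives~\eqref{eq:recursion} with $9$ in place of $5$. So~\eqref{eq:step} still holds, and again $M_n=e_n$. By assumption $e_n=0$, hence $t_j\varphi=0$ for all $j\ge n$. It follows that $\sigma(h_j)\le\delta_j$. By Lemma~\ref{lem:test}(c), $\norm{\sigma_{\Lambda_j}-\omega_{\Lambda_j}}_1\to0$, so $\sigma=\omega$.
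\end{proof}

It is essential that the constant $6$ does not depend on $m$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Fix $m=17$. Let $n$ be large, put $N=n+m$, and write
\[
T_x=\tau_x(t_n),\qquad\Psi_x=4^{-n}T_x^*T_x,\qquad H=\sum_x\Psi_x .
\]
For $\varphi\in\mc D$ we have $\langle\varphi,H\varphi\rangle=e_n^2$. Below, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in $\varphi\in\mc D$. Let $\Gamma=\Lambda_{N-1}$, so that $|\Gamma|\ge4^N$, and put $H_y=\sum_{x\in\Gamma}\Psi_{x+y}$. Following Knabe, we bound $\sum_y\norm{H_y\varphi}^2$ from both sides.

For the lower bound, write $\langle\varphi,H_0\varphi\rangle=4^{-n}\sum_{x\in\Gamma}\langle T_x\varphi,T_x\varphi\rangle$ and replace the first $T_x\varphi$ by $T_xt_N\varphi$. Lemma~\ref{lem:absorb} gives
\[
\langle\varphi,H_0\varphi\rangle\le\norm{t_N\varphi}\,\norm{H_0\varphi}+8R_N(\varphi)\,4^{-n}\sum_{x\in\Gamma}\norm{T_x\varphi}.
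\]
By Lemma~\ref{lem:scales}(a), the translates of $R_N(\varphi)$ have $\ell^2$-norm $o(1)2^ne_n$. Summing over all translates and using the Cauchy--Schwarz inequality, we obtain
\[
|\Gamma|\,e_n^2\le2^Ne_N\Bigl(\sum_y\norm{H_y\varphi}^2\Bigr)^{1/2}+o(1)|\Gamma|\,e_n^2 .
\]
Since $e_N\le6e_n$, it follows for large $n$ that
\begin{equation}\label{eq:lower}
e_n^2\le\frac{49}{|\Gamma|}\sum_y\norm{H_y\varphi}^2 .
\end{equation}

For the upper bound, put
\[
c(z)=\sum_x\operatorname{Re}\langle\Psi_x\varphi,\Psi_{x+z}\varphi\rangle,\qquad
w(z)=1-\frac{|\Gamma\cap(\Gamma+z)|}{|\Gamma|}.
\]
Then $0\le w(z)\le\min(1,2^{1-N}|z|)$. Expanding the squares, with all sums absolutely convergent, gives
\begin{equation}\label{eq:knabe}
\frac1{|\Gamma|}\sum_y\norm{H_y\varphi}^2=\norm{H\varphi}^2-\sum_zw(z)c(z).
\end{equation}
For every $z$ we have $|c(z)|\le\sum_x\norm{\Psi_x\varphi}^2\le4^{-n}e_n^2$. There are at most $81\cdot4^n$ points with $|z|\le2^{n+2}$, and for these $w(z)\le2^{3-m}$. They contribute at most $648\cdot2^{-m}e_n^2$ to~\eqref{eq:knabe}.

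Now let $2^{j+2}<|z|\le2^{j+3}$ with $j\ge n$. By~\eqref{eq:tail}, $T_0$ and $T_z$ are within $\delta_j$ of contractions with disjoint supports. So $[T_0,T_z]$ and $[T_0,T_z^*]$ have norm at most $4\delta_j$. Using $\operatorname{Re}\langle u,v\rangle\ge-\norm{u-v}^2$, we find
\[
\begin{split}
\operatorname{Re}\langle T_0^*T_0\varphi,T_z^*T_z\varphi\rangle
&=\operatorname{Re}\langle T_zT_0\varphi,T_0T_z\varphi\rangle+\operatorname{Re}\langle T_0\varphi,[T_0,T_z^*]T_z\varphi\rangle\\
&\ge-\norm{[T_0,T_z]\varphi}^2-4\delta_j\norm{T_0\varphi}\,\norm{T_z\varphi}.
\end{split}
\]
Lemma~\ref{lem:absorb}, with $j+4$ in place of $N$, shows that
\[
\norm{[T_0,T_z]\varphi}\le4\delta_j\norm{t_{j+4}\varphi}+8R_{j+4}(\varphi).
\]
We sum over translates, and use that $2^ie_i\le40^ie_n$ for $i\ge n$. The result is $c(z)\ge-\nu_je_n^2$, where
\[
\nu_j=4\delta_j+\Bigl(4\cdot40^{j+4}\delta_j+8\sum_{i\ge j+4}40^{i+1}\delta_{i-2}\Bigr)^2
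\]
is negligible. There are at most $4^{j+5}$ such points $z$. Hence the points with $|z|>2^{n+2}$ contribute at most $\sum_{j\ge n}4^{j+5}\nu_je_n^2=o(1)e_n^2$ to~\eqref{eq:knabe}.

Combining these estimates with~\eqref{eq:lower} gives
\[
e_n^2\le49\norm{H\varphi}^2+\bigl(49\cdot648\cdot2^{-17}+o(1)\bigr)e_n^2 .
\]
Since $49\cdot648\cdot2^{-17}<1/4$, we can fix $n\ge n_0$ such that
\[
\langle\varphi,H\varphi\rangle\le100\norm{H\varphi}^2\qquad(\varphi\in\mc D).
\]
As $\mc D$ is a core, $H$ has no spectrum in $(0,1/100)$.

Set $\Phi=100\,\Psi_0$. It is almost local by~\eqref{eq:tail}. Part (i) follows from $t_n\Omega=0$ and Lemma~\ref{lem:scales}(b). The inequality $\langle\varphi,\Psi_x\varphi\rangle\le\langle\varphi,H\varphi\rangle$ extends from $\mc D$ to the domain of $H$. By (i), a unit vector in the kernel of $H$ therefore defines the state $\omega$. It is then a multiple of $\Omega$, since the representation is irreducible. This proves (ii). Finally, if $F$ decays exponentially then $\delta_j=O(\exp(-c2^j))$ for some $c>0$, and if $F$ vanishes eventually then so does $\delta_j$. Thus (iii) follows from~\eqref{eq:tail}.
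\end{proof}

By grouping sites into cells, the theorem also applies to periodic states and gives a periodic interaction. Some homogeneity is needed, as the following example shows.

For each odd $L\ge3$ there is a triangular colour code of distance $L$ and diameter $O(L)$~\cite{BM}. We embed it in $\Z^2$ so that its faces have diameter at most a fixed number $r_0$. Its stabilizer group is generated by the Pauli products $X^f$ and $Z^f$ over the faces $f$. The binary code $\mc C$ spanned by the faces satisfies $\mc C^\perp=\mc C\cup(\mathbf1+\mc C)$, where the all-ones word $\mathbf 1$ has odd weight. Place these codes in disjoint regions, one for each $L$. Put each in the code state with $Z^{\mathbf1}=1$, and put the remaining spins in a pure product state. This defines a pure state $\omega$.

We claim that $\omega(PP')=\omega(P)\omega(P')$ for Pauli products $P,P'$ whose supports are more than $r_0$ apart. It suffices to consider one code. If a face operator anticommutes with one of $P,P'$, it commutes with the other, and both sides vanish. Otherwise both operators preserve the code space, and the claim is clear if one of them acts on it as a scalar. If neither does, each support contains the support of a word in $\mathbf1+\mc C$. Any two such words have odd overlap, so this case does not occur. Hence $\mu(X,r)=0$ for all $r\ge r_0$.

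Now let $\Phi_x$ be self-adjoint observables such that the $\tau_{-x}(\Phi_x)$ are bounded and almost local, uniformly in $x$. Let $a_L=X^{\mathbf1}$ act on the code of distance $L$. Then $a_L\Omega$ is a unit vector orthogonal to $\Omega$. The two vectors have the same marginal on every set that meets this code in fewer than $L$ sites. So $\omega(a_L\Phi_xa_L)-\omega(\Phi_x)$ decays faster than any power of $\sqrt L+r_x$, where $r_x$ is the distance from $x$ to the code. The sum over $x$, which is the excitation energy of $a_L\Omega$, tends to zero as $L\to\infty$. Thus no such interaction has $\Omega$ as a non-degenerate ground state with a gap.

\begin{thebibliography}{99}
\bibitem{BM} H.~Bombin and M.~A. Martin-Delgado. Topological quantum distillation. \emph{Phys. Rev. Lett.}, 97:180501, 2006.
\bibitem{FNW} M.~Fannes, B.~Nachtergaele, and R.~F. Werner. Finitely correlated states on quantum spin chains. \emph{Comm. Math. Phys.}, 144:443--490, 1992.
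\bibitem{FHKK} S.~T. Flammia, J.~Haah, M.~J. Kastoryano, and I.~H. Kim. Limits on the storage of quantum information in a volume of space. \emph{Quantum}, 1:4, 2017.
\bibitem{HK} M.~B. Hastings and T.~Koma. Spectral gap and exponential decay of correlations. \emph{Comm. Math. Phys.}, 265:781--804, 2006.
\bibitem{KS} A.~Kapustin and N.~Sopenko. Local Noether theorem for quantum lattice systems and topological invariants of gapped states. \emph{J. Math. Phys.}, 63:091903, 2022.
\bibitem{KLP} M.~J. Kastoryano, A.~Lucia, and D.~P\'erez-Garc\'ia. Locality at the boundary implies gap in the bulk for 2D PEPS. \emph{Comm. Math. Phys.}, 366:895--926, 2019.
\bibitem{Kim} I.~H. Kim. On the informational completeness of local observables. arXiv:1405.0137, 2014.
\bibitem{KLRS} I.~H. Kim, T.-C. Lin, D.~Ranard, and B.~Shi. Strict area law implies commuting parent Hamiltonian. arXiv:2404.05867, 2024.
\bibitem{KP} A.~Kitaev and J.~Preskill. Topological entanglement entropy. \emph{Phys. Rev. Lett.}, 96:110404, 2006.
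\bibitem{Kna} S.~Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. \emph{J. Stat. Phys.}, 52:627--638, 1988.
\bibitem{LW} M.~Levin and X.-G. Wen. Detecting topological order in a ground state wave function. \emph{Phys. Rev. Lett.}, 96:110405, 2006.
\bibitem{MWA} N.~Manoj, Z.~Weinstein, and J.~Alicea. Gapped parent Hamiltonians for the strongly deformed toric code. arXiv:2607.28740, 2026.
\bibitem{Naa} P.~Naaijkens. Haag duality and the distal split property for cones in the toric code. \emph{Lett. Math. Phys.}, 101:341--354, 2012.
\bibitem{N96} B.~Nachtergaele. The spectral gap for some spin chains with discrete symmetry breaking. \emph{Comm. Math. Phys.}, 175:565--606, 1996.
\bibitem{NS} B.~Nachtergaele and R.~Sims. Lieb--Robinson bounds and the exponential clustering theorem. \emph{Comm. Math. Phys.}, 265:119--130, 2006.
\bibitem{NSY} B.~Nachtergaele, R.~Sims, and A.~Young. Quasi-locality bounds for quantum lattice systems.~I. \emph{J. Math. Phys.}, 60:061101, 2019.
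\bibitem{OP} M.~Ohya and D.~Petz. \emph{Quantum Entropy and Its Use}. Springer, 1993.
\bibitem{SKK} B.~Shi, K.~Kato, and I.~H. Kim. Fusion rules from entanglement. \emph{Ann. Physics}, 418:168164, 2020.
\bibitem{SBT} D.~Sutter, M.~Berta, and M.~Tomamichel. Multivariate trace inequalities. \emph{Comm. Math. Phys.}, 352:37--58, 2017.
\end{thebibliography}
\end{document}
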